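\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gp}[3]{\langle #1,#2\rangle_{#3}}
\DeclareMathOperator*{\Lim}{Lim}

\title{Growth Gaps and Exponential Genericity without Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for all infinite finitely generated groups. Either the group has fixed price one, or every word metric on it obeys the counting laws of a free group: infinite normal subgroups lower the growth rate of the quotient, subgroups that are not co-amenable have a growth gap, and loxodromic elements are exponentially generic in every action of general type on a hyperbolic space. The second alternative includes every group with positive rank gradient, and hence some torsion groups. We derive these laws from a single inequality for product sets, through a transfer theorem which says that a set avoided by some random element is also avoided by word spheres. Acylindrically hyperbolic groups satisfy the same inequality.
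\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Theorems about typical elements of word balls are usually proved from negative curvature. Ding and Yang \cite{DY} have carried this approach to all acylindrically hyperbolic groups and all finite generating sets. They prove growth tightness and exponential genericity of WPD elements by following word geodesics in a projection complex. We show that such conclusions need no geometric hypothesis. They follow from one lower bound on the size of product sets, and a group that violates this bound has fixed price one.

Throughout, $G$ is an infinite group and $S$ is a finite symmetric generating set. We write $|g|$ for word length, $B_n$ and $S_n$ for the ball and sphere of radius $n$, and $\beta_n$ and $\sigma_n$ for their uniform probability measures. For $A\subseteq G$, put
\[
\omega(A,S)=\limsup_{n\to\infty}\frac1n\log|A\cap B_n|,
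\qquad \lambda=e^{\omega(G,S)}.
\]
The set $A$ has a \emph{growth gap} when $\omega(A,S)<\omega(G,S)$, and it is \emph{exponentially generic} when $1-\beta_n(A)$ decays exponentially. The group has \emph{fixed price one} when all its essentially free probability measure preserving actions have cost one \cite{Gab1}. An isometric action on a geodesic hyperbolic space is \emph{of general type} when it has two loxodromic elements with disjoint pairs of fixed points.

\begin{mainthm}[Counting dichotomy]\label{thm:A}
Let $G$ be an infinite finitely generated group. Either $G$ has fixed price one, or the following hold for every finite symmetric generating set $S$.
\begin{enumerate}
\item \emph{Purely exponential growth.} We have $\lambda>1$ and $|B_n|\asymp\lambda^n$.
\item \emph{Growth tightness.} Every infinite normal subgroup $N$ satisfies $\omega(G/N,\bar S)<\omega(G,S)$, where $\bar S$ is the image of $S$.
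\item \emph{Spectral gap.} If a $G$-set $Y$ has no invariant mean, then the operator norm of $\beta_n$ on $\ell^2(Y)$ decays exponentially. In particular, every subgroup that is not co-amenable has a growth gap.
\item \emph{Exponential genericity.} For every action of general type on a hyperbolic space $X$, there is $a>0$ such that the elements with stable translation length $\tau_X(g)\ge a|g|$ are exponentially generic.
\end{enumerate}
\end{mainthm}

Part (1) follows quickly from Slutsky's criterion for fixed price one \cite{Sl}. The substance of the theorem is in (2)--(4), which are not consequences of (1). For example, $F_2\times F_3$ with its standard generators satisfies (1) and violates each of the other three.

Cost enters the proof only through the following property.

\begin{defn}\label{def:Q}
The group $G$ has \emph{quadratic product growth} if there are a finite set $F\subseteq G$ and a constant $c>0$ such that
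\begin{equation}\label{eq:Q}
|AFA'|\ge c\,|A|\,|A'|\qquad\text{for all finite }A,A'\subseteq G.
\end{equation}
\end{defn}

\begin{mainthm}[Product growth implies growth gaps]\label{thm:B}
If $G$ has quadratic product growth, then \textup{(1)--(4)} hold for every finite symmetric generating set.
\end{mainthm}

\begin{mainthm}[Sources of product growth]\label{thm:C}
If $G$ does not have fixed price one, or if $G$ is acylindrically hyperbolic, then $G$ has quadratic product growth.
\end{mainthm}

Theorem \ref{thm:A} is the combination of these two. The second case of Theorem \ref{thm:C} shows that the hypothesis of Theorem \ref{thm:B} is weaker than that of \cite{DY}.

\subsection{Applications}
\noindent\textbf{1. Rank gradient and $\ell^2$-Betti numbers.}
Every free action of $G$ has cost at least $1+b_1^{(2)}(G)$ \cite{Gab2}. Also, let $(G_i)$ be a descending chain of finite index normal subgroups with trivial intersection. Its \emph{rank gradient} $\lim(\operatorname{rank}(G_i)-1)/[G:G_i]$ is the cost of the associated profinite action minus one \cite{AN}.

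\begin{cor}
Conclusions \textup{(1)--(4)} hold for every infinite finitely generated group that has positive first $\ell^2$-Betti number, or positive rank gradient along some such chain.
\end{cor}

This covers the residually finite torsion groups of Osin \cite{Os} and Schlage-Puchta \cite{SP}, which have no loxodromic or contracting element in any action.

\medskip
\noindent\textbf{2. The set of growth rates.}
The constant $c$ that we obtain from cost depends only on the group and on $|S|$. This gives an analogue of the theorem of Fujiwara and Sela on hyperbolic groups \cite{FS}.

\begin{cor}\label{cor:wo}
Suppose that $G$ is equationally noetherian and does not have fixed price one. Then the numbers $\omega(G,S)$, as $S$ ranges over the finite symmetric generating sets, form a well-ordered set.
\end{cor}

\subsection{The main mechanism}
A random walk is easy to steer away from an exceptional set, because we may choose its law. We have no such freedom with the uniform measure on a sphere. Our central result says that, under \eqref{eq:Q}, it is enough to find \emph{some} random element that avoids the set and all its translates.

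\begin{defn}
A sequence of functions $\varphi_n:G\to[0,1]$ is \emph{small} if
\begin{equation}\label{eq:small}
\inf_\kappa\ \sup_{a\in G}\ \limsup_{n\to\infty}\ \sup_{b\in G}\ \sum_{g}\kappa(g)\,\varphi_n(agb)=0,
\end{equation}
where $\kappa$ ranges over the finitely supported probability measures on $G$. A set is small if the constant sequence given by its indicator is small.
\end{defn}

For a set, the left side of \eqref{eq:small} is its Solecki submeasure \cite{So,Ban}. It involves no metric and no bound on the support of $\kappa$. Let $m_n=\frac1n\sum_{k<n}\sigma_k$.

\begin{mainthm}[Transfer theorem]\label{thm:D}
Suppose that $G$ has quadratic product growth. For every $S$ and every small sequence $(\varphi_n)$, we have $\sum_g m_n(g)\varphi_n(g)\to0$.
\end{mainthm}

\subsection{Previous work and comparison}
Growth tightness was defined by Grigorchuk and de la Harpe \cite{GH}. It was proved for hyperbolic groups in \cite{AL}, for cocompact actions with contracting elements in \cite{ACT,Ya}, and for acylindrically hyperbolic groups in \cite{DY}. The relation between co-amenability and subgroup growth goes back to Grigorchuk and Cohen, and was extended to hyperbolic settings in \cite{CDS,CDST}. Genericity of loxodromics for arbitrary actions of hyperbolic groups is the subject of \cite{GTT}. For mapping class groups, genericity in all word metrics is due to Choi \cite{Ch}, and the exponential rate, for all WPD actions, is due to Ding and Yang \cite{DY}. Each of these proofs uses a negatively curved space. The contribution here is the removal of that space. We regard the consequences for acylindrically hyperbolic groups as by-products.

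On the measured side, Slutsky \cite{Sl} proved that $G$ has fixed price one if $|AB_1A^{-1}|/|A|^2$ can be made arbitrarily small. His criterion follows related work in \cite{FMW,Kh,BB}. The first half of Theorem \ref{thm:C} is a two-set version of his argument. Other lower bounds for product sets in negative curvature appear in \cite{DS,SY}. Theorem \ref{thm:D} plays the role of Kesten's pattern theorem for self-avoiding walks \cite{Kes}.

The method has limits. The exponential rates are not effective, and we do not prove that co-amenable subgroups have full growth. We do not recover the results of \cite{DY} on stable word length or conjugacy classes. Direct products of infinite groups and cocompact lattices of higher rank fail \eqref{eq:Q}, by the computations in \cite{Sl}.

\subsection{Proof strategy}
An insertion argument normally has to locate the inserted pieces in the resulting element, and geometry is what makes this possible. Our argument never locates them.

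\medskip
\noindent\textbf{(1).} We take a limit of the averaged balls and obtain a finite measure space. On it we define an operator $T_\kappa$. This operator multiplies on the left by a $\kappa$-random element, then by an element of $F$, then by a very long random element, and it discards the outcomes of unbounded multiplicity. By \eqref{eq:Q}, a definite part of the mass survives.

\medskip
\noindent\textbf{(2).} Once normalized, all iterates of $T_\kappa$ lie below one function whose integral is bounded independently of $\kappa$. Otherwise we could split many insertions between two factors in many different ways, and the product of the two factors would violate \eqref{eq:Q}. Khezeli \cite{Kh} and Slutsky \cite{Sl} exploit a multiplicity of this kind in direct products.

\medskip
\noindent\textbf{(3).} We choose $\kappa_0$ so that this majorant is almost as large as possible. Adding rare insertions with any other law $\kappa$ can hardly enlarge it. So one fixed function accounts for elements that contain a $\kappa$-random piece, whatever $\kappa$ is. This proves Theorem \ref{thm:D}. Cutting geodesics into blocks then turns its qualitative conclusion into exponential estimates.

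\medskip
\noindent\textbf{Organization.}
Section \ref{sec:prelim} contains elementary consequences of \eqref{eq:Q}. The majorant is constructed in Section \ref{sec:major}, and Theorem \ref{thm:D} is proved in Section \ref{sec:transfer}. Sections \ref{sec:tight} and \ref{sec:lox} complete Theorem \ref{thm:B}. The two cases of Theorem \ref{thm:C} occupy Sections \ref{sec:cost} and \ref{sec:AH}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:lox} we assume \eqref{eq:Q}, except in \S\ref{ss:hyp}. We fix $S$ and an integer $r\ge1$ with $F\subseteq B_r$.

\subsection{Growth of balls}

\begin{lem}\label{lem:pure}
We have $\lambda>1$ and $\lambda^n\le|S_n|\le|B_n|\le C_0\lambda^n$ for all $n\ge0$, where $C_0=\lambda^r/c$.
\end{lem}

\begin{proof}
By \eqref{eq:Q}, the sequence $u_n=c|B_{n-r}|$, $n\ge r$, is supermultiplicative. Hence $u_n\le\lambda^n$. It is unbounded, so $\lambda>1$. The spheres then have growth rate $\lambda$ too, and their sizes are submultiplicative. This gives the lower bound.
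\end{proof}

This is part (1) of Theorem \ref{thm:B}. The next lemma will produce the exponential rates.

\begin{lem}\label{lem:blocks}
For $N\ge n\ge1$ and $k=\lfloor N/n\rfloor$, we have
$\sigma_N\le(N+1)\,C_0^{k+1}\,m_n^{*k}*m_{N+1}$.
\end{lem}

\begin{proof}
If $|h|<t$, then $m_t(h)\ge\lambda^{-|h|}/(C_0t)$. Given $g\in S_N$, cut $k$ successive pieces with lengths in $[0,n)$ from a geodesic word for $g$. This gives $n^k$ distinct factorizations $g=g_1\cdots g_kh$. Each has probability at least $C_0^{-k-1}n^{-k}(N+1)^{-1}\lambda^{-N}$, while $\sigma_N(g)\le\lambda^{-N}$.
\end{proof}

\subsection{A weighted product inequality}

\begin{lem}\label{lem:weighted}
Let $u,v,w:G\to[0,\infty)$ be finitely supported, with $u(g)v(h)\le w(gsh)$ for all $g,h\in G$ and $s\in F$. If the nonzero values of $u$ lie in $[a,b]$, where $a>0$, then
\[
c\,\|u\|_1\|v\|_1\le\bigl(1+\log(b/a)\bigr)\|w\|_1 .
\]
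\end{lem}

\begin{proof}
Apply \eqref{eq:Q} to $A_\xi=\{u>\xi\}$ and $A'_\eta=\{v>\eta\}$, and integrate over $\xi,\eta>0$. This gives $c\|u\|_1\|v\|_1\le\iint|A_\xi FA'_\eta|\,d\xi\,d\eta$. If $z\in A_\xi FA'_\eta$, then $\xi<b$ and $\max(\xi,a)\,\eta\le w(z)$. These pairs $(\xi,\eta)$ have area $(1+\log(b/a))w(z)$. Now sum over $z$.
\end{proof}

\subsection{Hyperbolic spaces}\label{ss:hyp}
A $\delta$-hyperbolic space is a geodesic space whose Gromov product satisfies $\gp xzo\ge\min(\gp xyo,\gp yzo)-\delta$ for all points $o,x,y,z$. An action of general type has, for every $q$, loxodromic elements $h_1,\dots,h_q$ with pairwise disjoint pairs of fixed points. For a base point $o$ there is then a constant $C$ with
\begin{equation}\label{eq:schottky}
\gp{h_i^ko}{h_j^lo}o\le C\qquad(i\ne j,\ k,l\in\mathbb Z).
\end{equation}
Consequently, for any point $y$ and any $k$, at most one index $i$ has $\gp{h_i^ko}yo>C+\delta$.

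\section{A uniform majorant for repeated insertions}\label{sec:major}

\subsection{Setup}
Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$. We write $\wedge$ for the minimum.

\medskip
\noindent\textbf{The graded monoid.}
Let $\Sigma=\{(g,k)\in G\times\mathbb Z:|g|\le k\}$, a submonoid of $G\times\mathbb Z$. For $x=(g,k)$, write $\bar x=g$ and $\deg x=k$. The degree is additive, unlike word length. Define
\[
\nu_n(x)=\tfrac1n\lambda^{-\deg x}\ \text{ if }\deg x<n,
\qquad \nu_n(x)=0\ \text{ otherwise}.
\]
By Lemma \ref{lem:pure}, $\nu_n$ has total mass in $[1,C_0]$, and each degree carries mass at most $C_0/n$. So a bounded number of degrees may always be ignored as $n\to\infty$.

\medskip
\noindent\textbf{The limit space.}
Let $\cB=\ell^\infty(\mathbb N\times\Sigma)$, the space of uniformly bounded sequences $f=(f_n)$ of real functions on $\Sigma$. It equals $C(\Omega)$ for a compact space $\Omega$, and the formula
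\[
\int f\,d\nu=\lim_{n\to\cU}\sum_x f_n(x)\nu_n(x)
\]
defines a finite Radon measure $\nu$ on $\Omega$. We write $L^1=L^1(\Omega,\nu)$ and denote its norm by $\|\cdot\|$. Functions on $\Sigma$ and subsets of $\Sigma$ are viewed as constant sequences.

The space $\cB$ is dense in $L^1$, and every bounded element of $L^1$ has a representative in $\cB$ with the same bounds. To see the latter, take approximants $f^{(j)}\in\cB$ with these bounds and with $\|f^{(j+1)}-f^{(j)}\|<2^{-j}$. Put $f_n=f_n^{(j(n)+1)}$, where $j(n)\le n$ is maximal such that the first $j(n)$ of these inequalities hold in $\ell^1(\nu_n)$.

\medskip
\noindent\textbf{Translations.}
For $x\in\Sigma$ and $f\in\cB$, define $xf$ by
\[
(xf)_n(xy)=\lambda^{\deg x}f_n(y),
\qquad (xf)_n=0\ \text{ outside }x\Sigma .
\]
This extends to an action of $\Sigma$ on $L^1$ by linear isometries that preserve the lattice operations. For $f\ge0$ and a constant $L$,
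\begin{equation}\label{eq:trunc}
x(f\wedge L)=(xf)\wedge\lambda^{\deg x}L .
\end{equation}
In particular, translations preserve convergence in measure. For a finitely supported measure $\alpha$ on $\Sigma$, put $\alpha f=\sum_x\alpha(x)\,xf$. A measure on $G$ is regarded as a measure on $\Sigma$ through $g\mapsto(g,|g|)$.

We call $f\in L^1$ \emph{monotone} if $f\ge0$ and $xf\le\lambda^{\deg x}f$ for all $x\in\Sigma$. For $f\in\cB$, this says that for each fixed $x$ the inequality $f_n(y)\le f_n(xy)$ holds up to an error of norm zero. The constant function $\one$ is monotone. By \eqref{eq:trunc}, truncations of monotone functions are monotone.

\medskip
\noindent\textbf{Forgetting the degree.}
For $f\in\cB$, put
\[
(Ef)_n(g,k)=(1-\lambda^{-1})\sum_{d\ge0}\lambda^{-d}f_n(g,|g|+d).
\]
For $g\in B_{n-1}$, the sums $\sum_k(Ef)_n(g,k)\nu_n(g,k)$ and $\sum_kf_n(g,k)\nu_n(g,k)$ differ by $O(\lambda^{-n}/n)$. Hence $E$ extends to a positive operator on $L^1$. It satisfies $\int\psi\,Ef=\int\psi f$ whenever $\psi\in\cB$ does not depend on the degree. Moreover, for nonnegative $f^1,\dots,f^J\in\cB$,
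\begin{equation}\label{eq:E}
\Bigl\|\max_jEf^j\Bigr\|=\lim_{n\to\cU}\sum_{h\in G}\max_j\sum_l f^j_n(h,l)\,\nu_n(h,l).
\end{equation}

\subsection{Insertion operators and the main proposition}
For a norm-bounded sequence of nonnegative functions $f^{(t)}\in L^1$, define
\[
\Lim_t f^{(t)}=\sup_{L\in\mathbb N}\ \Bigl(\text{weak-}\!\lim_{t\to\cU}\ f^{(t)}\wedge L\Bigr).
\]
The weak limits exist in $L^2$ and increase with $L$. This is a form of the biting limit of \cite{BC}. It is positively homogeneous and order preserving. It is additive, because
\[
(f+f')\wedge L\le f\wedge L+f'\wedge L\le(f+f')\wedge2L.
\]
It commutes with translations by \eqref{eq:trunc}. Finally, for bounded $\psi\ge0$,
\begin{equation}\label{eq:fatou}
\int\psi\,\Lim_tf^{(t)}\le\lim_{t\to\cU}\int\psi f^{(t)} .
\end{equation}

It follows that
\[
\Pi f=\Lim_t\ \nu_tf\qquad(f\ge0)
\]
extends to a positive linear operator on $L^1$ of norm at most $C_0$. For fixed $x$, we have $\delta_x*\nu_t\le\lambda^{\deg x}\nu_t$ up to a measure of mass $O(1/t)$. Therefore $\Pi f$ is monotone for every $f\ge0$.

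Let $\rho=\sum_{s\in F}\delta_{(s,r)}$. For a finitely supported probability measure $\kappa$ on $G$, define the \emph{insertion operator}
\[
T_\kappa f=\Pi(\rho\,\kappa f).
\]

\begin{prop}\label{prop:main}
There is $K\ge1$ with the following property. For every $\kappa$ there is $\theta_\kappa>0$ such that $U_\kappa=\theta_\kappa^{-1}T_\kappa$ satisfies, for every monotone $f$,
\begin{enumerate}
\item[(a)] $K^{-2}\|f\|\le\|U_\kappa^jf\|\le K^2\|f\|$ for all $j\ge0$;
\item[(b)] $\bigl\|\max_{0\le j<J}EU_\kappa^jf\bigr\|\le2K^5\|f\|$ for all $J\ge1$.
\end{enumerate}
\end{prop}

It is essential that $K$ does not depend on $\kappa$, even though $\kappa$ may be supported on very long elements.

\subsection{Preparatory results}
Let $\fS$ be the set of operators obtained from $\Pi$ and the translations by compositions and positive linear combinations. We first approximate these operators by actual convolutions.

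\begin{lem}\label{lem:approx}
Let $T\in\fS$, and let a finite family of nonnegative functions in $L^1$ be given. There are finitely supported measures $\alpha_i$ on $\Sigma$ such that $\alpha_if\to Tf$ in measure for every $f$ in the family.
\end{lem}

\begin{proof}
The property holds for translations and passes to positive combinations. It also passes to a composition $TT'$: first approximate $T$ on the functions $T'f$ by one measure $\alpha$, then use that $\alpha$ preserves convergence in measure. It remains to treat $\Pi$.

Fix $\varepsilon>0$. The following choices can be made for all members $f$ of the family at once. Put $f^{(t)}=\nu_tf$, and let $h_L$ be the weak limit of $f^{(t)}\wedge L$. Choose $L$ with $\|\Pi f-h_L\|<\varepsilon$. Then choose an integer $q>C_0L^2/\varepsilon^2$ and a number $L'\ge\max(L,q/\varepsilon)$. For $\cU$-almost every $t$,
\[
\|f^{(t)}\wedge L'-f^{(t)}\wedge L\|<\varepsilon .
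\]
Among these $t$, choose $t_1,\dots,t_q$ successively so that the functions $f^{(t_i)}\wedge L-h_L$ have pairwise inner products less than $\varepsilon^2$. Their average then has $L^2$-norm at most $2\varepsilon$.

Outside a set of measure at most $qC_0\|f\|/L'\le C_0\|f\|\varepsilon$, all the $f^{(t_i)}$ are at most $L'$. Off that set, the measure $\alpha=\frac1q\sum_i\nu_{t_i}$ gives a function $\alpha f$ within $O(\varepsilon)$ of $\Pi f$ in $L^1$.
\end{proof}

The next lemma is an upper bound. It rests on the fact that a product of bounded multiplicity has a left factor of bounded multiplicity.

\begin{lem}\label{lem:upper}
For $T\in\fS$, $f\ge0$ and bounded $\psi\ge0$,
\[
\int\psi\cdot T\Pi f\le\|T\one\|\ \sup_{x\in\Sigma}\int\psi\cdot xf .
\]
In particular, $\|T\Pi f\|\le\|T\one\|\,\|f\|$.
\end{lem}

\begin{proof}
Denote the supremum by $\Psi$. Let $\alpha$ be finitely supported. Then $\alpha\one$ is represented by the function
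\begin{equation}\label{eq:D}
D(z)=\sum_{x:\ z\in x\Sigma}\alpha(x)\lambda^{\deg x},
\end{equation}
which satisfies $D(zy)\ge D(z)$. Let $Y=\{D\le L\}\subseteq\Sigma$. If $z\notin Y$, then $z\Sigma$ misses $Y$, so $zf$ vanishes on $Y$. Hence
\[
\int_Y\psi\cdot\alpha\nu_tf\le(\alpha*\nu_t)(Y)\,\Psi .
\]
The measures $\alpha*\nu_t$ and $D\cdot\nu_t$ differ by mass $O(1/t)$. So the limit of $(\alpha*\nu_t)(Y)$ along $\cU$ is at most $\|D\wedge L\|$. Since $\alpha\Pi f=\Lim_t\alpha\nu_tf$, inequality \eqref{eq:fatou} gives
\[
\int_{\{\alpha\one\le L\}}\psi\cdot\alpha\Pi f\le\|\alpha\one\wedge L\|\,\Psi .
\]
By Lemma \ref{lem:approx}, we can choose $\alpha_i$ with $\alpha_i\one\to T\one$ and $\alpha_i\Pi f\to T\Pi f$ almost everywhere. Fatou's lemma on the left and bounded convergence on the right give $\int_{\{T\one<L\}}\psi\cdot T\Pi f\le\|T\one\|\Psi$. Let $L\to\infty$.
\end{proof}

The remaining two lemmas are lower bounds, and both come from \eqref{eq:Q}.

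\begin{lem}\label{lem:survive}
For every $f\ge0$, we have $\|\Pi\rho f\|\ge c\|f\|$.
\end{lem}

\begin{proof}
We may assume that $f\in\cB$ and $0\le f\le M$. For $k\ge0$, let $W^k$ be the maximum of the functions $\lambda^{-k}\,(gs,k+r)f$ over $g\in B_k$ and $s\in F$. Thus
\[
W^k_n(z,k+r+l)=\lambda^r\max\{f_n(h,l):h\in B_l,\ z\in B_kFh\},
\]
with $\max\varnothing=0$. Applying \eqref{eq:Q} to $B_k$ and the superlevel sets of $f_n(\cdot,l)$ gives
\[
\sum_zW^k_n(z,k+r+l)\ge c\lambda^r|B_k|\sum_hf_n(h,l).
\]
Hence $\|W^k\|\ge c\lambda^{-k}|B_k|\,\|f\|\ge c\|f\|$. Since $(\nu_t\rho f)\wedge\lambda^rM\ge\frac1t\sum_{k<t}W^k$, the lemma follows.
\end{proof}

The last lemma is the key one. It says that no operator in $\fS$ can merge many monotone functions that live on different parts of $G$.

\begin{lem}\label{lem:key}
There is a constant $C_1$ such that, for all $T\in\fS$ and all monotone $f^1,\dots,f^J$,
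\[
\|T\one\|\cdot\Bigl\|\max_jEf^j\Bigr\|\le C_1\Bigl\|\max_jTf^j\Bigr\| .
\]
\end{lem}

\begin{proof}
After truncating, we may assume that $f^j\in\cB$ and $0\le f^j\le M$. By Lemma \ref{lem:approx} and bounded convergence, it suffices to prove that
\begin{equation}\label{eq:goal}
\|\alpha\one\wedge L\|\cdot\Bigl\|\max_jEf^j\Bigr\|\le C_1\|W\|,
\qquad W=LM\wedge\max_j\alpha f^j,
\end{equation}
for every finitely supported $\alpha$ and every $L$. We fix a large integer $R$ and construct three functions on $G$ to which Lemma \ref{lem:weighted} applies.

\medskip
\noindent\textbf{Step 1: The left factor.}
Let $D$ be as in \eqref{eq:D}, extended by zero to $G\times\mathbb Z$. Then $D(g,k)$ is the sum of $\alpha(x)\lambda^{\deg x}$ over those $x$ with $\deg x+|\bar x^{-1}g|\le k$. Put $e(g,k)=D(g,k)\wedge L-D(g,k-1)\wedge L$. We have
\begin{equation}\label{eq:e}
\sum_ke(g,k)\le L,\qquad
0\le e(g,k)\le\sum_{x:\ \deg x+|\bar x^{-1}g|=k}\alpha(x)\lambda^{\deg x}.
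\end{equation}
Define $u(g)=\frac1R\sum_{k<R}\lambda^{-k}e(g,k)$. Summing a geometric series gives
\begin{equation}\label{eq:u}
\|u\|_1\ge(1-\lambda^{-1})\sum_{z\in\Sigma}(D(z)\wedge L)\,\nu_R(z).
\end{equation}
The function $e$ takes finitely many values. So the nonzero values of $u$ lie in $[e_0\lambda^{-R}/R,\ L/R]$, where $e_0>0$ does not depend on $R$.

\medskip
\noindent\textbf{Step 2: The right factor.}
Put $\tilde f^j_n(y)=\min\{f^j_n(xy):\deg x\le R+r\}$. By monotonicity, $\tilde f^j=f^j$ in $L^1$. Define
\[
v_n(h)=\max_j\sum_l\tilde f^j_n(h,l)\,\nu_n(h,l).
\]
By \eqref{eq:E}, $\|v_n\|_1$ tends to $\|\max_jEf^j\|$ along $\cU$.

\medskip
\noindent\textbf{Step 3: The product.}
Fix $g,h\in G$, $s\in F$ and $m\ge|gsh|$. We claim that
\begin{equation}\label{eq:merge}
\sum_{\substack{k+l+r=m\\ k<R,\ l\ge|h|}}e(g,k)\,\tilde f^j_n(h,l)\le W_n(gsh,m).
\end{equation}
The left side is at most $LM$, by the first part of \eqref{eq:e}. Now suppose that $x$ satisfies $\deg x+|\bar x^{-1}g|=k$, where $(k,l)$ occurs in the sum. Then
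\[
(gsh,m)=x\cdot\bigl(\bar x^{-1}gs,\ k-\deg x+r\bigr)\cdot(h,l).
\]
The middle factor belongs to $\Sigma$ and has degree at most $R+r$. Therefore
\[
\lambda^{\deg x}\tilde f^j_n(h,l)\le(xf^j)_n(gsh,m).
\]
Each $x$ occurs for at most one $k$. By the second part of \eqref{eq:e}, the left side of \eqref{eq:merge} is thus also at most $(\alpha f^j)_n(gsh,m)$. This proves the claim.

Multiply \eqref{eq:merge} by $\lambda^{r-m}/(Rn)$ and sum over $m$. We obtain $u(g)v_n(h)\le w_n(gsh)$, where
\[
w_n(z)=\frac{\lambda^r}{Rn}\sum_{|z|\le m<n+R+r}\lambda^{-m}W_n(z,m).
\]
Along $\cU$, the norms $\|w_n\|_1$ tend to $\lambda^r\|W\|/R$. Lemma \ref{lem:weighted} now gives
\[
c\,\|u\|_1\Bigl\|\max_jEf^j\Bigr\|
\le\frac{1+\log(L/e_0)+R\log\lambda}{R}\,\lambda^r\|W\| .
\]
Let $R\to\cU$ and use \eqref{eq:u}. This yields \eqref{eq:goal} with $C_1=\lambda^r\log\lambda/\bigl(c(1-\lambda^{-1})\bigr)$.
\end{proof}

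\subsection{Proof of Proposition \ref{prop:main}}
Put $K=\max(1,C_1,|F|/c)$. For $f\ge0$, the function $T_\kappa f$ is monotone, and it has norm at least $c\|f\|$ by Lemma \ref{lem:survive}. So Lemma \ref{lem:key} with $J=1$ and Lemma \ref{lem:upper} give
\begin{equation}\label{eq:twosided}
cK^{-1}\|T\one\|\,\|f\|\le\|TT_\kappa f\|\le|F|\,\|T\one\|\,\|f\|
\qquad(T\in\fS,\ f\ge0).
\end{equation}
Let $p_i=\|T_\kappa^i\one\|$, so that $p_0\ge1$ and $p_{i+1}\ge cp_i$. For monotone $f$, Lemma \ref{lem:key} and the upper bound in \eqref{eq:twosided} give
\[
K^{-1}p_i\|f\|\le\|T_\kappa^if\|\le Kp_i\|f\|\qquad(i\ge0).
\]
Taking $f=T_\kappa^j\one$, we get $K^{-1}p_ip_j\le p_{i+j}\le Kp_ip_j$. By Fekete's lemma, there is $\theta_\kappa>0$ with $K^{-1}\theta_\kappa^i\le p_i\le K\theta_\kappa^i$. This proves (a).

For (b), apply Lemma \ref{lem:key} to $T=\sum_{i<J}U_\kappa^i$ and the monotone functions $U_\kappa^jf$, $j<J$. By (a), $\|T\one\|\ge JK^{-2}$. On the other hand, each $TU_\kappa^jf$ is bounded by the same function $\sum_{m<2J}U_\kappa^mf$, whose norm is at most $2JK^2\|f\|$. The factors $J$ cancel, and (b) follows. \qed

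\section{Small sets have density zero}\label{sec:transfer}

We now prove Theorem \ref{thm:D}. Suppose that $\sum_gm_n(g)\varphi_n(g)$ does not tend to zero, and choose $\cU$ so that its limit along $\cU$ is positive. We shall bound the quantity under the infimum in \eqref{eq:small} from below, uniformly in $\kappa$.

\subsection{Choosing an extremal majorant}
Define $\psi^k\in\cB$ by
\[
\psi^k_n(x)=\sum_{a\in B_k}\varphi_n(a\bar x).
\]
The image of $\nu_n$ in $G$ dominates $m_n$, so $\int\psi^0>0$. Let $f_0=\sup_k(1\wedge k\psi^k)$, the indicator of the set $Z=\bigcup_k\{\psi^k>0\}$. Since $x\psi^k\le\lambda^{\deg x}\psi^{k+\deg x}$, the function $f_0$ is monotone. Also $Ef_0=f_0$ and $f_0\ne0$. It follows that translations, $\Pi$ and $E$ all preserve the class of functions that vanish outside $Z$.

By Proposition \ref{prop:main}(b), the number
\[
\Theta=\sup_{\kappa,J}\Bigl\|\max_{j<J}EU_\kappa^jf_0\Bigr\|
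\]
is finite. Put $\varepsilon=\|f_0\|/(5K^2)$. Choose $\kappa_0$ and $J$ so that
\[
\Phi=\max_{j<J}EU_{\kappa_0}^jf_0
\quad\text{satisfies}\quad\|\Phi\|>\Theta-\varepsilon .
\]
The function $\Phi$ vanishes outside $Z$, and the sets $\{\psi^k<1/k\}$ decrease to the complement of $Z$. So we can fix $k$ such that $\psi=\psi^k$ satisfies
\begin{equation}\label{eq:tail}
\int_{\{\psi<1/k\}}\Phi<\varepsilon .
\end{equation}

\subsection{Adding rare insertions}
Now let $\kappa$ be arbitrary. For $0\le\eta<1$, write $T_\eta$, $\theta_\eta$ and $U_\eta$ for the objects attached to the measure $(1-\eta)\kappa_0+\eta\kappa$. Thus $T_\eta=(1-\eta)T_0+\eta T_\kappa$.

\begin{lem}\label{lem:stay}
If $\eta>0$ is small enough, then $\int\psi\cdot U_\eta^jf_0\ge\varepsilon/k$ for all $j$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:main}(a), $\log\theta_\eta$ is the uniform limit of the continuous functions $\eta\mapsto\frac1j\log\|T_\eta^j\one\|$. Hence $\theta_\eta\to\theta_0$ as $\eta\to0$. For small $\eta$, the function $\Phi_\eta=\max_{j<J}EU_\eta^jf_0$ is therefore within $\varepsilon$ of $\Phi$.

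Let $j$ be arbitrary, and put $h=EU_\eta^jf_0$. The definition of $\Theta$ gives $\|\max(h,\Phi_\eta)\|\le\Theta$. So $\|(h-\Phi_\eta)^+\|\le2\varepsilon$, and hence $\|(h-\Phi)^+\|\le3\varepsilon$. Since $\|h\|\ge5\varepsilon$, we get $\|h\wedge\Phi\|\ge2\varepsilon$. By \eqref{eq:tail}, $h$ has integral at least $\varepsilon$ over $\{\psi\ge1/k\}$. Finally, $\int\psi\cdot U_\eta^jf_0=\int\psi h$.
\end{proof}

Put
\[
\Delta=\sup\Bigl\{\int\psi\cdot x\kappa f\ :\ x\in\Sigma,\ f\ge0,\ \|f\|\le1\Bigr\}.
\]

\begin{lem}\label{lem:occur}
For $0<\eta<1$, we have $\limsup_j\int\psi\cdot U_\eta^jf_0\le K^4\Delta\|f_0\|$.
\end{lem}

\begin{proof}
Expand according to the leftmost occurrence of $T_\kappa$:
\begin{equation}\label{eq:expand}
T_\eta^jf_0=(1-\eta)^jT_0^jf_0+\sum_{i<j}\eta(1-\eta)^i\,T_0^iT_\kappa T_\eta^{j-1-i}f_0 .
\end{equation}
Applying \eqref{eq:twosided} to both $\kappa$ and $\kappa_0$ gives $\|T_0^iT_\kappa f\|\ge K^{-2}\|T_0^{i+1}f\|$ for $f\ge0$. Also $T_\eta\ge(1-\eta)T_0$. So each of the $j$ summands has norm at least $\eta K^{-2}$ times that of the first term. The first term therefore carries at most a fraction $K^2/(\eta j)$ of the total norm.

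For the summands, Lemma \ref{lem:upper} and \eqref{eq:twosided} give
\[
\int\psi\cdot T_0^iT_\kappa f\le\|T_0^i\one\|\,|F|\,\Delta\,\|f\|\le K^2\Delta\,\|T_0^iT_\kappa f\|
\qquad(f\ge0).
\]
Dividing \eqref{eq:expand} by $\theta_\eta^j$, we conclude that
\[
\int\psi\cdot U_\eta^jf_0\le\Bigl(K^2\Delta+\frac{K^2\|\psi\|_\infty}{\eta j}\Bigr)\|U_\eta^jf_0\| .
\]
The last factor is at most $K^2\|f_0\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The two lemmas give $\Delta\ge1/(5kK^6)$. For nonnegative $f\in\cB$,
\[
\int\psi\cdot x\kappa f=\lim_{n\to\cU}\sum_yf_n(y)\nu_n(y)\sum_{a\in B_k}\sum_g\kappa(g)\,\varphi_n(a\bar xg\bar y).
\]
Since $\cB$ is dense in $L^1$, it follows that
\[
\sup_a\ \limsup_n\ \sup_b\ \sum_g\kappa(g)\varphi_n(agb)\ \ge\ \frac{\Delta}{|B_k|}\ \ge\ \frac1{5kK^6|B_k|}.
\]
The integer $k$ was fixed before $\kappa$. Hence $(\varphi_n)$ is not small.
\end{proof}

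\section{Growth tightness and spectral gaps}\label{sec:tight}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Let $N$ be an infinite normal subgroup, and let $V$ contain one shortest element of each coset of $N$. Let $\kappa$ be uniform on a finite set $P\subseteq N$. For any $a,b\in G$, the set $aPb$ lies in one coset, so it meets $V$ at most once. As $P$ can be arbitrarily large, $V$ is small. By Theorem \ref{thm:D}, $m_n(V)\to0$.

The number $|V\cap S_k|$ is the size of the $k$-sphere in $G/N$, so it is submultiplicative in $k$. If $G/N$ had the same growth rate as $G$, we would have $|V\cap S_k|\ge\lambda^k$ for all $k$. Then $m_n(V)\ge1/C_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(3)]
Let $\pi$ be the representation on $\ell^2(Y)$. Since $Y$ has no invariant mean, $\|\pi(\beta_1)\|<1$. Choose nonnegative unit vectors $v_n,v_n'$ with $\langle\pi(m_n)v_n,v_n'\rangle\ge\frac12\|\pi(m_n)\|$, and set $\varphi_n(g)=\langle\pi(g)v_n,v_n'\rangle\in[0,1]$. For all $a,b,n$,
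\[
\sum_g\kappa(g)\varphi_n(agb)\le\|\pi(\kappa)\| .
\]
Taking for $\kappa$ a high convolution power of $\beta_1$ shows that $(\varphi_n)$ is small. So $\|\pi(m_n)\|\to0$.

Fix $n$ with $C_0\|\pi(m_n)\|\le1/2$. Lemma \ref{lem:blocks} gives $\|\pi(\sigma_N)\|\le C_0(N+1)2^{-\lfloor N/n\rfloor}$. By Lemma \ref{lem:pure}, exponential decay passes from spheres to balls. For a subgroup $H$, take $Y=G/H$ and note that $\beta_N(H)\le\|\pi(\beta_N)\|$.
\end{proof}

\section{Genericity of loxodromic elements}\label{sec:lox}

Let $G$ act on a $\delta$-hyperbolic space $X$, with an action of general type, and fix $o\in X$.

\subsection{Preparatory lemmas}

\begin{lem}\label{lem:spread}
For every $\varepsilon>0$ there is $L>0$ such that, for every $D$ and all sufficiently large $n$,
\[
m_n\{g:d(o,go)\le D\}\le\varepsilon
\qquad\text{and}\qquad
\sup_{y\in X}m_n\{g:\gp{go}yo>L\}\le\varepsilon .
\]
\end{lem}

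\begin{proof}
Take $h_1,\dots,h_q$ as in \eqref{eq:schottky}. Put $x_i=h_i^t$ with $t$ large, and let $\kappa$ be uniform on these elements. Given $z\in X$, all indices but at most one satisfy $\gp{x_i^{-1}o}zo\le C+\delta$. For these indices, $\gp{x_io}{x_iz}o\ge d(o,x_io)-C-\delta$. If $t$ is large, any two distinct such indices therefore satisfy
\begin{equation}\label{eq:apart}
\gp{x_iz}{x_jz}o\le C+2\delta
\qquad\text{and}\qquad d(x_iz,x_jz)>2D .
\end{equation}
Taking $z=bo$, we see that at most two of the elements $ax_ib$ move $o$ by at most $D$. Since $q$ is arbitrary, the set $\{g:d(o,go)\le D\}$ is small. Theorem \ref{thm:D} gives the first assertion.

Suppose that no $L$ gives the second. Then there are $n_1<n_2<\cdots$ and points $y_l$ such that the sets $V_l=\{g:\gp{go}{y_l}o>l\}$ satisfy $m_{n_l}(V_l)>\varepsilon$. Let $\varphi_{n_l}$ be the indicator of $V_l$, and let $\varphi_n=0$ for all other $n$. If $ax_ib$ and $ax_jb$ both lie in $V_l$, then
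\[
\gp{x_ibo}{x_jbo}o\ge l-\delta-d(o,ao).
\]
For fixed $a$ and large $l$, \eqref{eq:apart} thus allows at most two indices with $ax_ib\in V_l$, whatever $b$ is. So $(\varphi_n)$ is small, which contradicts Theorem \ref{thm:D}.
\end{proof}

The next proof adapts the method of persistent segments from random walks \cite{MT}.

\begin{lem}\label{lem:drift}
There are $a,C_2>0$ such that $\sigma_N\{g:d(y,gy')\le aN\}\le C_2e^{-aN}$ for all $N$ and all $y,y'\in X$.
\end{lem}

\begin{proof}
Choose $\varepsilon$ with $3C_0\varepsilon^{1/8}\le1/2$. Take $L$ from Lemma \ref{lem:spread}, put $D=3L+2\delta+2$, and fix $n$ for which that lemma holds. Let $g_1,\dots,g_k$ be independent with law $m_n$. Write
\[
z_i=g_1\cdots g_io,\qquad z=g_1\cdots g_ky',\qquad t_i=d(y,z_i).
\]
Call an index $i$ \emph{good} if
\[
d(z_{i-1},z_i)>D,\qquad \gp y{z_i}{z_{i-1}}\le L,\qquad \gp{z_{i-1}}z{z_i}\le L .
\]
Any one of these conditions fails throughout a given set $J$ of indices with probability at most $\varepsilon^{|J|}$. For the second, reveal the $g_i$ from left to right. For the third, reveal them from right to left and use the symmetry of $m_n$.

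Let $I\subseteq\{1,\dots,k\}$, and let $i\in I$ be different from $\min I$. Let $j$ be the first index that maximizes $t_j$ over $j\in I$, $j<i$. Say that $i$ \emph{repeats in $I$} if $\gp{z_j}{z_i}{z_{i-1}}>L$. For fixed $I$, the point $z_j$ depends only on $g_1,\dots,g_{i-1}$. So all members of a given $J\subseteq I$ repeat in $I$ with probability at most $\varepsilon^{|J|}$.

There are $3^k$ pairs $J\subseteq I$. Outside an event of probability at most $4\cdot3^k\varepsilon^{k/8}$, at least $k/2$ indices are therefore good and do not repeat in the set of good indices. We show that in this case
\begin{equation}\label{eq:far}
d(y,z)\ge k/2-L-\delta .
\end{equation}

Let $i$ be good. Then $t_i\ge t_{i-1}+D-2L\ge1$. Also $\gp y{z_{i-1}}{z_i}>D-L>L+\delta$, so hyperbolicity and the third condition give $\gp yz{z_i}\le L+\delta$. Hence
\begin{equation}\label{eq:near}
d(y,z)\ge\gp{z_i}zy\ge t_i-L-\delta .
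\end{equation}
For two good indices, \eqref{eq:near} and hyperbolicity imply $d(z_i,z_j)\le|t_i-t_j|+2L+4\delta$. If moreover $t_j>t_i-1$, then
\[
2\gp{z_j}{z_i}{z_{i-1}}
\ge(t_j-t_{i-1})+D-(t_j-t_i+2+2L+4\delta)
\ge2D-4L-4\delta-2>2L .
\]
So each good index that does not repeat raises the running maximum of $t_i$, taken over good indices, by at least $1$. Together with \eqref{eq:near}, this proves \eqref{eq:far}.

The estimate is uniform in $y'$. Put $k=\lfloor N/n\rfloor$, and apply Lemma \ref{lem:blocks}, conditioning on the last factor. We obtain
\[
\sigma_N\{g:d(y,gy')<k/2-L-\delta\}\le4C_0(N+1)2^{-k},
\]
which implies the lemma.
\end{proof}

\subsection{Estimating translation lengths}
We pass from displacement to translation length through cyclic conjugates, as in \cite{BMSS}.

\begin{proof}[Proof of Theorem \ref{thm:B}(4)]
Let $g\in S_N$, and let $p$ be the midpoint of $[o,go]$. Thinness of the triangle with vertices $g^{-1}o,o,go$ gives
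\[
d(p,gp)\le\max\{0,\ d(o,go)-2\gp{g^{-1}o}{go}o\}+O(\delta).
\]
The right side is at most $\tau_X(g)+O(\delta)$, by the local-to-global estimate for the sequence $(g^io)$.

A geodesic word for $g$ traces a path of length $O(N)$ from $o$ to $go$. By \cite[Proposition III.H.1.6]{BH}, this path comes within $O(\log N)$ of $p$. So $g=uv$ with $|u|+|v|=N$ and
\[
d(o,vuo)=d(uo,guo)\le\tau_X(g)+O(\log N).
\]
If $\tau_X(g)\le aN/4$ and $N$ is large, then $d(o,vuo)\le aN/2$.

We count the pairs $(u,v)\in S_i\times S_{N-i}$ with this last property. Fix the shorter of the two elements, and apply Lemma \ref{lem:drift} to the longer one. This leaves at most $C_0^2C_2\lambda^Ne^{-aN/2}$ pairs for each $i$. Hence $\sigma_N\{g:\tau_X(g)\le aN/4\}$ decays exponentially. Lemma \ref{lem:pure} gives the corresponding statement for balls.
\end{proof}

\section{Application I: Groups without fixed price one}\label{sec:cost}

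We use the theorem of Ab\'ert and Weiss \cite{AW}: for an infinite finitely generated group, Bernoulli shifts have maximal cost among essentially free actions. Suppose that $G$ does not have fixed price one. Then the shift on $[0,1]^G$ has cost $1+\varepsilon$, where $0<\varepsilon\le|S|$.

Consequently, consider any directed graph on $G$ that is connected as an undirected graph and is constructed equivariantly from independent labels. Its expected out-degree at the identity is at least $1+\varepsilon$. The construction below is that of \cite{Sl}, with two families of centers in place of one.

\begin{prop}\label{prop:cost}
Inequality \eqref{eq:Q} holds with $F=B_1$ and $c=\varepsilon/\bigl(2\log^2(6|S|/\varepsilon)\bigr)$.
\end{prop}

\begin{proof}
Let $A,A'$ be finite and nonempty, and put $t=\log(6|S|/\varepsilon)$. Let $P,P'\subseteq G$ be independent Bernoulli subsets with densities $\min(1,t/|A|)$ and $\min(1,t/|A'|)$. Draw the following edges.
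\begin{enumerate}
\item[(i)] From each $v\in PA$, draw an edge to $va^{-1}$, where $a$ is the first element of $A$, in a fixed order, with $va^{-1}\in P$.
\item[(ii)] From each $x\in P$, draw an edge to every $y\in P'\cap xAB_1A'$.
\item[(iii)] For $v\in G$ and $s\in S$, draw an edge from $v$ to $vs$ if $v\notin PA$, or $vs\notin PA$, or $vsA'\cap P'=\varnothing$.
\end{enumerate}
Suppose that (iii) does not join $v$ to $vs$. Then (i) joins $v$ and $vs$ to points of $P$, and (ii) joins both of these points to any point of $vsA'\cap P'$. So the graph is connected.

Each of the three events in (iii) has probability at most $e^{-t}$. Hence
\[
1+\varepsilon\le1+t^2\,\frac{|AB_1A'|}{|A||A'|}+3|S|e^{-t}.
\]
The last term equals $\varepsilon/2$.
\end{proof}

This proves the first case of Theorem \ref{thm:C}, and with it Theorem \ref{thm:A}.

\begin{proof}[Proof of Corollary \ref{cor:wo}]
We follow the limit group argument of \cite{FS}. Suppose that generating sets $S^{(i)}$ have strictly decreasing growth rates $\log\lambda_i$. Let $c_i$ be the constants given by Proposition \ref{prop:cost}. By Lemma \ref{lem:pure}, the corresponding balls satisfy $|B_n^{(i)}|\le\lambda_i^{n+1}/c_i$. The case $n=1$ shows that $|S^{(i)}|$ is bounded.

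Pass to a subsequence on which $|S^{(i)}|$, and hence $c_i=c$, is constant, and on which the marked groups converge. Let $\Gamma$ be the limit and $\log\lambda_\infty$ its growth rate. Each ball of $\Gamma$ agrees with $B^{(i)}_n$ for large $i$. So $\lambda_\infty^n\le(\lim_i\lambda_i)^{n+1}/c$ for all $n$, and thus $\lambda_\infty\le\lim_i\lambda_i$.

Since $G$ is equationally noetherian, the relations of $\Gamma$ are equivalent over $G$ to finitely many of them. Hence $(G,S^{(i)})$ is a marked quotient of $\Gamma$ for large $i$. Then $\lambda_i\le\lambda_\infty$, which contradicts strict decrease.
\end{proof}

\section{Application II: Acylindrically hyperbolic groups}\label{sec:AH}

Let $G$ be acylindrically hyperbolic. By \cite[Theorem 1.2]{Bal}, it has an acylindrical action of general type on a quasi-tree $X$. Acylindricity means that for every $\epsilon$ there are $R$ and $M$ such that any two points at distance at least $R$ are both moved by at most $\epsilon$ by at most $M$ elements. By \cite{Ker}, there is a map $\iota$ from $X$ to a real tree $\mathcal T$ that changes distances by a bounded additive amount.

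Root $\mathcal T$ at $\iota(o)$. The \emph{height} of a point is its distance from the root. A point $y$ is a \emph{descendant} of $v$ if $v$ lies between the root and $y$.

\begin{proof}[Proof of the second case of Theorem \ref{thm:C}]
Take $h_1,\dots,h_4$ and $C$ as in \eqref{eq:schottky}. Below, $O(1)$ denotes a quantity bounded in terms of $X$, $\iota$ and $C$ only. Fix a large integer $R$. Let $F=\{h_1^t,\dots,h_4^t\}$, where $t$ is so large that each element of $F$ moves $o$ by at least $2R$. Let $A,A'\subseteq G$ be finite and nonempty.

\medskip
\noindent\textbf{Step 1: Aligned pairs.}
For each $b\in A'$, at most one $f\in F$ has $\gp{f^{-1}o}{bo}o>C+\delta$. So there are a three-element set $F_0\subseteq F$ and a set $A''\subseteq A'$ with $|A''|\ge|A'|/4$ such that this never happens for $f\in F_0$ and $b\in A''$.

Call $(a,f)\in A\times F_0$ \emph{aligned} if $\gp{a^{-1}o}{fo}o\le C+\delta$. Every $a\in A$ belongs to at least two aligned pairs. For an aligned pair, let $v(a,f)$ be the point at height $d(o,ao)+R$ between the root and $\iota(afo)$. If $R$ is large, the following hold.
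\begin{enumerate}
\item[(i)] For $b\in A''$, the point $\iota(afbo)$ is a descendant of $v(a,f)$. Indeed, hyperbolicity gives $\gp o{afbo}{afo}=O(1)$, so $\gp{afo}{afbo}o\ge d(o,ao)+2R-O(1)$.
\item[(ii)] If $(a,f)$ and $(a,f')$ are distinct aligned pairs, then the segments from the root to $v(a,f)$ and $v(a,f')$ separate at height $d(o,ao)+O(1)$. Indeed, $\gp{afo}{af'o}o=d(o,ao)+O(1)$.
\item[(iii)] Let $p_f$ be the point of $[o,fo]$ at distance $R$ from $o$. Then $\iota(ap_f)$ is within $O(1)$ of $v(a,f)$, and $\iota(ao)$ is within $O(1)$ of the ancestor of $v(a,f)$ at distance $R$.
\end{enumerate}

\medskip
\noindent\textbf{Step 2: Bounded multiplicity.}
Suppose that $v(a,f)$ and $v(a',f)$ lie on a common unit segment along which the height is monotone. By (iii), the element $a^{-1}a'$ moves both $o$ and $p_f$ by $O(1)$. This bound does not depend on $R$. We may therefore take $R$ large enough for acylindricity to apply, with constant $M$. Each such unit segment then contains $v(a,f)$ for at most $3M$ aligned pairs.

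\medskip
\noindent\textbf{Step 3: Counting leaves.}
Let $\mathcal T_0$ be the finite tree spanned by the root and all the points $v(a,f)$. Let $\ell$ be the number of its leaves other than the root. Cutting $\mathcal T_0$ at its branch points leaves at most $2\ell$ edges. By (ii), every $v(a,f)$ has a branch point as a proper ancestor within distance $2R$. So it lies in the first $2R$ units of an edge. By Step 2,
\[
|A|\le2\ell\cdot2R\cdot3M .
\]
Every leaf other than the root has the form $v(a,f)$. Choose one such pair for each leaf. Distinct leaves have no common descendant in $\mathcal T$, so by (i) the corresponding sets $afA''$ are disjoint. Therefore
\[
|AFA'|\ge\ell\,|A''|\ge\frac{|A|\,|A'|}{48RM}.\qedhere
\]
\end{proof}

\end{document}
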